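# Luttinger-liquid behaviour at arbitrary coupling for one-dimensional quantum gases with convex repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haldane conjectured that a one-dimensional quantum fluid behaves at large scales like a free boson field whose parameters are fixed by the equation of state. Outside exactly solvable models, proofs have required weak coupling. We prove the long-wavelength density part of the conjecture, at every density and coupling, for a class of convex repulsions that includes $gr^{-\nu}$ with $\nu>2$. We also prove an upper bound on the one-body density matrix with exactly Haldane's exponent.

## 1. Introduction

### 1.1 The result

Consider $N$ bosons on a circle of length $L=N\ell$, at density $\rho=1/\ell$, with

$$H=-\frac12\sum_{j=1}^N\partial_{x_j}^2+\frac12\sum_{i,j=1}^N{\sum_{n\in\mathbb Z}}'\,V(|x_i-x_j+nL|).$$

The prime omits $i=j,\ n=0$. We take the Friedrichs extension from smooth functions vanishing near collisions. We assume that $V\in C^2(0,\infty)$, that $V,V'\to0$ at infinity, and that for some $\alpha\in(0,1]$ and $q\ge5$,

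$$c\,r^{-4-\alpha}\le V''(r)\le Cr^{-q}\quad(r\le1),\qquad c\,r^{-q}\le V''(r)\le Cr^{-3-\alpha}\quad(r\ge1).\tag{V}$$

There is no smallness assumption. The dipolar gas $gr^{-3}$ and the van der Waals gas $gr^{-6}$ satisfy (V) for all $g>0$.

Let $E_N$ and $\Psi\ge0$ be the ground-state energy and the normalised ground state. The *ground-state process* $\{x_j(t)\}$ is the stationary Markov process with semigroup $\Psi^{-1}e^{-t(H-E_N)}\Psi$, extended $L$-periodically to the line. Its correlations are the imaginary-time density correlations. The one-body density matrix is
$$\gamma_N(R)=N\int\Psi(0,Y)\Psi(R,Y)\,dY.$$

**Theorem.** Assume (V).

**(A) Equation of state.** The limit $e(\ell)=\lim_N E_N/N$ exists, belongs to $C^2(0,\infty)$, and satisfies $e''>0$.

Fix $\ell$ and put
$$v=\ell\sqrt{e''(\ell)},\qquad K=\pi\rho/v.$$
Let $N\to\infty$ and $R=R_N\to\infty$ with $R/N\to0$.

**(B) Free boson limit.** For $t\in\mathbb R$ and real $\phi\in C_c^\infty(\mathbb R)$, the variables $\sum_j\phi(x_j(Rt)/R)-\rho R\int\phi$ converge jointly, in law and in all moments, to a centred Gaussian field with covariance
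$$\frac K{4\pi^2}\int_{\mathbb R}|\xi|\,e^{-v|\xi||t_1-t_2|}\,\hat\phi_1(\xi)\overline{\hat\phi_2(\xi)}\,d\xi,\qquad \hat\phi(\xi)=\int\phi(x)e^{-i\xi x}dx.$$

**(C) Counting statistics.** The number of particles in an interval of length $R$ is asymptotically normal, with variance $(K/\pi^2+o(1))\log R$.

**(D) Phonons.** If $0\ne\xi_N\in\frac{2\pi}L\mathbb Z$ and $\xi_N\to0$, then $H-E_N$ has an eigenvalue $(1+o(1))v|\xi_N|$ at total momentum $\xi_N$.

**(E) Anomalous decay.** $\gamma_N(R)\le R^{-1/(2K)+o(1)}$.

Let $\mathcal U(\rho)=\rho\,e(1/\rho)$ be the energy per unit length. The parameters in (B) then satisfy Haldane's relations $vK=\pi\rho$ and $v/K=\mathcal U''(\rho)/\pi$. At equal times, (B) is the smeared form of Feynman's formula $S(\xi)\sim|\xi|/2v$ for the structure factor.

By Girardeau's map, (A)–(D) also hold for an odd number of spinless fermions, and the modulus of their density matrix is at most $\gamma_N$. If $K<1/2$, every thermodynamic limit of the fermionic density matrix is therefore integrable, so the momentum distribution has no Fermi jump. For $V=gr^{-\nu}$ we show $K\le C_\nu(g\rho^{\nu-2})^{-1/2}$, so this occurs at strong coupling.

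### 1.2 Previous results and what is new

The conjecture is due to Haldane [1]. Rigorous results have been of two kinds.

* **Solvable models.** These include the Luttinger model [2], impenetrable bosons [3], and the potential $g/r^2$ [4].
* **Weak coupling.** Benfatto, Gallavotti, Procacci and Scoppola [5] proved anomalous decay for continuum fermions. Benfatto, Falco and Mastropietro [6, 7] proved Haldane's relations for non-solvable lattice fermions. These renormalisation-group theorems give precise correlation asymptotics, but require a small short-range interaction.

For the power-law gases above, the Luttinger description has rested on bosonisation and Monte Carlo simulation [8, 9]. To my knowledge, the Theorem is the first proof of the free boson limit and of Haldane's velocity relations at arbitrary coupling for a quantum gas with no known exact solution.

It does not establish all of Haldane's predictions. I do not prove the lower bound matching (E), the $2k_F$ density exponent, or the sharp fermionic exponent.

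### 1.3 Method

The starting idea is that of Ferreira and Valencia-Guevara [10]. A singular repulsion on the circle becomes convex on monotone lifts to the line, so the associated gradient flow is contractive and stable under limits. We apply this to the world lines of the quantum particles. Brascamp and Lieb [11] used convexity on ordered configurations for one-dimensional jellium; see [12, 13] for classical Riesz gases.

The lifted world lines form a gradient interface. From interface theory we borrow the coupling of Funaki and Spohn [14] and the link between fluctuations and homogenisation of Naddaf and Spencer [15]. For uniformly convex nearest-neighbour lattice models, Armstrong and Wu [16] identified the covariance with the Hessian of the surface tension; see also [17]. Those theorems do not apply here, because our interaction is singular, degenerate and of infinite range. Part (E) uses a tilting argument in the spirit of McBryan and Spencer [18].

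**Notation.** Constants are independent of $N$ unless indicated, and locally uniform in $\ell$. We write $z=(t,j)$ and $\int dz=\sum_j\int dt$. The norm $\|\cdot\|$ is that of $L^2(dz)$, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. On $\mathbb Z_N$ we use $\hat f_k=N^{-1/2}\sum_jf_je^{-ikj}$, with $k\in\frac{2\pi}N\mathbb Z\cap(-\pi,\pi]$.

## 2. Ordered world lines

### 2.1 Lifting and regularising

Lift a configuration to an increasing sequence $x_j=j\ell+u_j$, $j\in\mathbb Z$, with $u_{j+N}=u_j$. Put $\nabla_mf_j=f_{j+m}-f_j$ and $\nabla=\nabla_1$, with adjoints $\nabla_m^*$. The gaps are $r_j=\nabla x_j$. The potential energy
$$W=\sum_{j\in\mathbb Z_N}\sum_{m\ge1}V(\nabla_mx_j)$$
is a convex function of $u$.

Symmetric wave functions are functions of the lift invariant under the relabelling $x_j\mapsto x_{j+1}$. With $\bar u=N^{-1}\sum_ju_j$,
$$H=-\frac1{2N}\partial_{\bar u}^2+H^{\rm rel},$$
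where $H^{\rm rel}$ is a Dirichlet Schrödinger operator on the simplex $\{\bar u=0,\ r_j>0\}$. Its positive ground state $\psi$ is unique, hence cyclically invariant. The ground-state process consists of the stationary $\psi$-diffusion $u-\bar u$ and an independent Brownian motion $\bar u$, of variance $|t|/N$ and started uniformly modulo $L$.

For small $\delta>0$, let $V_m\in C^2(\mathbb R)$ equal $V$ on $[m\delta,\infty)$ and be quadratic on $(-\infty,m\delta]$. By (V),
$$V_m''(y)\le Cm^{-3-\alpha}\bigl(1+(\delta\vee y/m)^{-q}\bigr),\qquad V_1''(y)\ge c(1+|y|)^{-q}.\tag{1}$$
For $T\ge1$, let $\mu$ be the law on functions $u:(\mathbb R/T\mathbb Z)\times\mathbb Z_N\to\mathbb R$ with action
$$S(u)=\int\Big[\tfrac12(\partial_tu)^2+\tfrac\delta2u^2+\sum_mV_m(\nabla_mx)\Big]dz.$$
The first two terms define the Gaussian reference measure. The law $\mu$ is log-concave, translation invariant and centred.

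*Removing the cutoffs* means letting $T\to\infty$ and then $\delta\to0$, with $N$ fixed. Let $W_\delta$ be $W$ with $V_m$ in place of $V$. By Feynman–Kac, the first limit gives the ground-state process of $H_\delta=-\frac12\Delta+\frac\delta2|u|^2+W_\delta$, in which $\bar u$ decouples.

We have $W_\delta=W$ where all gaps exceed $\delta$, and $W_\delta\ge V(\delta)$ elsewhere. Trial functions compactly supported in the simplex, Rellich's theorem and Fatou's lemma show that the ground-state energies converge to $E_N$ and that the relative ground states converge to $\psi$ in $L^2$. The relative semigroups converge strongly, by Feynman–Kac and dominated convergence. Removing the cutoffs therefore gives convergence of the finite-dimensional laws of $u-\bar u$, and of $-T^{-1}\log\operatorname{Tr}e^{-TH_\delta}$ to $E_N$.

We use two standard inequalities. Borell's inequality [19] states that a real log-concave variable satisfies
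$$\|X\|_p\le Cp\|X\|_1.\tag{2}$$
In particular, convergence in law of such variables implies convergence of moments.

The Brascamp–Lieb inequality [20] states that $\operatorname{Var}F\le\mathbb E\sup_h[2F(h)-S''(h,h)]$ for linear $F$. It gives
$$\operatorname{Var}\int b\,\nabla u\le C\|b\|^2\,\mathbb E(1+|r|)^q,\qquad \log\mathbb E\,e^{\int g\,\partial_tu}\le\tfrac12\|g\|^2,\qquad \mathbb E\,u(z)^2\le C/\delta.\tag{3}$$
Here $g$ has bounded variation in $t$, and its integral is defined by parts. For the second bound, apply the inequality to every linear tilt of $\mu$. That bound also lets us approximate time integrals by Riemann sums uniformly in the cutoffs. Hence the first two bounds pass to the ground-state process for compactly supported $b,g$.

### 2.2 Moment bounds

**Lemma 1.** For the ground-state process and all $p<\infty$:

(a) $\|r\|_p\le C_p$, and $\mathbb E|\hat u_k|^2\le C/|k|$ for $k\ne0$;

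(b) $\|u_j(t)-u_0(0)\|_p^2\le C_p\log(2+|j|+|t|)$ for $|t|\le N$;

(c) $\|1/r\|_p\le C_p$.

*Proof.* A gap is nonnegative and log-concave with mean $\ell$, so (2) bounds its moments. By (3), $\mathbb E|\hat u_k(t)-\hat u_k(0)|^2\le|t|$, and the average of $\hat u_k$ over $[0,\tau]$ has second moment at most $C/(\tau k^2)$. Taking $\tau=1/|k|$ gives (a). Distinct modes are orthogonal, so summing over modes and using (2) gives (b).

In particular,
$$\mathbb P(x_m-x_0\le m\ell/2)\le C_pm^{-p}.\tag{4}$$
Thus $\Xi_n=\sum_{i=1}^n\sum_{m\ge1}(1+\nabla_mx_i)^{-2}$ satisfies $\|\Xi_n\|_p\le C_pn$.

For (c), let $P(\eta)=\mathbb P(r_0<\eta)$, with $\eta$ small. Fix $1\le i<N$. Take a cutoff $\theta(r_0,r_i)\in[0,1]$ that equals $1$ on $\{r_0\le\eta,\ r_i\ge\ell/2\}$, is supported in $\{r_0\le2\eta,\ r_i\ge\ell/4\}$, and is $C/\eta$-Lipschitz. The ground-state identity gives
$$\langle\theta\psi,(H^{\rm rel}-E_N)\theta\psi\rangle=\tfrac12\mathbb E|\operatorname{grad}\theta|^2\le C\eta^{-2}P(2\eta).$$

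Translate $\theta\psi$ by moving particles $1,\dots,i$ to the right by $\ell/8$. The translate is supported in the simplex and has the same kinetic energy. The term $V(r_0)$ becomes at most $V(\ell/8)$. Every shortened distance $y$ is at least $r_i\ge\ell/4$, and its energy increases by at most $C(1+y)^{-2}$. Since $H^{\rm rel}\ge E_N$,
$$\mathbb E[\theta^2V(r_0)]\le C\eta^{-2}P(2\eta)+C\,\mathbb E[\theta^2\Xi_i].$$

Let $n=\lfloor\eta^{-\alpha/2}\rfloor$ and $i\le n$. Splitting at $\Xi_i=\eta^{-2}$ bounds the last expectation by $\eta^{-2}P(2\eta)+C_p\eta^p$. If $r_0<\eta$, then either $x_{n+1}-x_1\le n\ell/2$, or $r_i>\ell/2$ for some $i\le\min(n,N-1)$. Summing over $i$, and using (4) and $V(\eta)\ge c\eta^{-2-\alpha}$, gives
$$P(\eta)\le C\eta^{\alpha/2}P(2\eta)+C_p\eta^p.$$
Iteration gives $P(\eta)\le C_p\eta^p$ for every $p$. ∎

**Lemma 2.** Put $Y_m=(\delta\vee\nabla_mx/m)^{-1}$. Given $N$ and $p$, if $\delta$ is small and then $T$ is large, $\mu$ satisfies
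$$\|r\|_p+\sup_m\|Y_m\|_p\le C_p,\tag{M}$$
with $C_p$ independent of $N$.

*Proof.* The moments of $r$ converge by log-concavity. The ground-state identity for $H_\delta$, with a cutoff in $r_0$ alone, gives
$$V(\eta)\,\mathbb P_\delta(r<\eta)\le C_N\eta^{-2}\,\mathbb P_\delta(r<2\eta)\qquad(\delta\le\eta\le1/2).$$
Hence $\mathbb P_\delta(r<\eta)\le C_{N,p}\eta^p$ in this range, for all $p$. This gives uniform integrability, so $\|Y_1\|_p$ converges to the norm in Lemma 1(c).

Jensen's inequality on the event that all gaps exceed $\delta$ gives
$$\|Y_m\|_p\le\|Y_1\|_p+\delta^{-1}\bigl(N\,\mathbb P(r<\delta)\bigr)^{1/p}.$$
The last term vanishes when the cutoffs are removed. ∎

Call a sequence $(N_n,\ell_n,\delta_n,T_n)\to(\infty,\ell,0,\infty)$ *admissible* if, for each $p$, (M) holds uniformly in $n$. By Lemma 2, this is so whenever $\delta_n$ is chosen small enough and then $T_n$ large enough.

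## 3. The gradient flow in infinite volume

For a smooth source $b$, let $F=\int b\,\nabla u\,dz$ and $d\mu^b=e^Fd\mu/\mathbb Ee^F$. Introduce an auxiliary time $s$ and the noisy gradient flow
$$\partial_su=\partial_t^2u-\sum_m\nabla_m^*V_m'(\nabla_mx)-\delta u+\nabla^*b+\sqrt2\,\dot{\mathcal W},\tag{5}$$
where $\dot{\mathcal W}$ is white noise. The nonlinearity is globally Lipschitz, and by convexity the flow contracts $L^2$ distances at rate $\delta$. Such an equation has a unique stationary solution [21]. This solution is continuous, is a translation-covariant function of the noise and the source, and has law $\mu^b$ at each $s$.

We work on the space $\Omega$ of white noise on $\mathbb R\times(\mathbb R\times\mathbb Z)$, with shifts $\tau_{s,z}$. Each torus uses the noise in a fundamental domain centred at $0$, and solutions are extended periodically. Let $B_R=\{|t|,|j|\le R\}$. A random variable is *local* if it depends only on the noise in some $\mathbb R\times B_R$.

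For two fields $x,x'$ with the same cutoffs, define
$$a_m=\int_0^1V_m''\bigl((1-\theta)\nabla_mx+\theta\nabla_mx'\bigr)d\theta.$$
If both satisfy (M), then (1) gives
$$\|a_m\|_p\le C_pm^{-3-\alpha},\qquad\|1/a_1\|_p\le C_p,\qquad\|V_m'(\nabla_mx)\|_2\le Cm^{-2-\alpha}.\tag{6}$$
The last bound follows from the first by taking $x'_j=j\ell$.

Differences of solutions obey noise-free equations of the form
$$\partial_s\chi=\partial_t^2\chi-\sum_m\nabla_m^*\sigma_m+h.\tag{7}$$
The next lemma will give uniqueness both for (5) and for its linearisation.

**Lemma 3.** Let $R\ge2$ and $0<\theta\le1$. Suppose that random fields solve (7) in distributions on $\mathbb R\times B_{2R}$, with $\sigma_m\nabla_m\chi\ge0$ and $\sum_mm\sup_{s,z}\mathbb E|\sigma_m|\le A$. Suppose that, for almost all $s$ and $z,z'\in B_{2R}$,
$$\mathbb E|\chi(s,z)-\chi(s,z')|\le\theta^2R,\qquad\mathbb E|h(s,z)|\le1/R.$$
If $\kappa(z)=\mathbb E\min(1,\sigma_1\nabla\chi)(s,z)$ does not depend on $s$, then
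$$\operatorname*{ess\,inf}_{B_R}\kappa\le C(1+A)\theta.$$

*Proof.* Take a probability density $\eta$ supported in $B_R$, smooth in $t$, with $\int|\partial_t^2\eta|\le CR^{-2}$ and $\int|\nabla_m\eta|\le Cm/R$. Put $M=\theta R$. Let $\Theta$ be smooth and convex, with $\Theta(y)=y^2/2$ for $|y|\le M$ and $|\Theta'|\le2M$. Set
$$y=\chi-\int\eta\chi,\qquad\beta=\int\eta\,\Theta'(y).$$

Since $(\Theta'(y)-\beta)\partial_t^2y\le\partial_t^2(\Theta(y)-\beta y)$,
$$\frac d{ds}\int\eta\,\Theta(y)\le\int(\partial_t^2\eta)(\Theta(y)-\beta y)+\int\eta\,(\Theta'(y)-\beta)\Big(h-\sum_m\nabla_m^*\sigma_m\Big).$$
For locally integrable solutions this holds in distributions, by mollifying in $(s,t)$.

Sum by parts, take expectations, and average over a long interval of $s$. The left side disappears because $\mathbb E\int\eta\,\Theta(y)$ is bounded. Every term $\sigma_m\nabla_m\Theta'(y)$ is nonnegative. Keeping only $m=1$, the long-time average of $\mathbb E\int\eta\,\sigma_1\nabla\Theta'(y)$ is at most
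$$CM\bigl(R^{-2}\theta^2R+A/R+1/R\bigr)\le C(1+A)\theta.$$
Finally, $\nabla\Theta'(y)=\nabla\chi$ unless $|y|>M$ at one end of the edge. That event has probability at most $2\theta$. ∎

**Proposition 4.** For each $\ell$ there is a positive $\mathsf r\in L^2(\Omega)$ with the following property. Along every admissible sequence with $\ell_n\to\ell$, the stationary solutions with $b=0$ satisfy $r^n(s,z)\to\mathsf r\circ\tau_{s,z}$ in $L^2$, for each $(s,z)$.

*Proof.* Fix $\theta$, then take $R$ large, then take $n,n'$ large. Temporarily drive the two systems by noises that agree on $\mathbb R\times B_{2R}$ and are independent elsewhere.

Put $\chi=x^n-x^{n'}$. Let $\sigma_m=V'(\nabla_mx^n)-V'(\nabla_mx^{n'})$ when $\nabla_mx^n\ge m\delta_n$ and $\nabla_mx^{n'}\ge m\delta_{n'}$, and let $\sigma_m=0$ otherwise. By (M), the second case has probability $o(1)$, uniformly in $m$. By (3) and (6), equation (7) holds with $A\le C$ and $\sup\mathbb E|h|=o(1)$.

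Applying (3) to indicator functions gives, on $B_{2R}$,
$$\mathbb E|\chi(s,z)-\chi(s,z')|\le C\sqrt R+4R|\ell_n-\ell_{n'}|\le\theta^2R.$$
Lemma 3 yields $z\in B_R$ with $\kappa(z)\le C\theta$. By (M) and strict convexity of $V$,
$$\|r^n(0,z)-r^{n'}(0,z)\|_2\le\omega(\theta),\qquad\text{where }\omega(\theta)\to0\text{ as }\theta\to0.$$

Let $Y$ be the conditional expectation of $r^{n'}(0,z)$ given the shared noise. By conditional independence, $Y$ is within $2\omega(\theta)$ of each of the two gaps in $L^2$. Each of these statements concerns only one system, so both hold in the original coupling.

Translating on each torus gives one variable $Y'$, depending only on the noise in $\mathbb R\times B_{3R}$, within $2\omega(\theta)$ of both $r^n(0)$ and $r^{n'}(0)$. Thus $r^n(0)$ is Cauchy. Translating $Y'$ once more gives the assertion at any fixed $(s,z)$. Interlacing two sequences shows that the limit depends only on $\ell$. Positivity follows from (M). ∎

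Let $\mathsf x_m(s,z)$ be the limit of $\nabla_mx^n(s,z)$, and put $\mathsf a_m=V''(\mathsf x_m)$. These stationary fields inherit the bounds (6).

## 4. Linear response and the equation of state

**Proposition 5.** For each $\ell$ there is a number $D=D(\ell)$ with the following property. Let $\chi_n,\sigma_{m,n},h_n$ be fields on $\Omega$ solving (7) everywhere. Suppose that, for $\mathcal D\in\{\partial_t,\nabla\}$ and with suprema over $(s,z)$:

(i) $\sup\|\mathcal D\chi_n\|_{3/2}\le C$, $\ \sup\|h_n\|_2\to0$, and $\sum_{m\ge M}m\sup\|\sigma_{m,n}\|_{3/2}\le CM^{-\alpha/2}$ for all $M\ge1$;

(ii) $\sigma_{m,n}-\mathsf a_m\nabla_m\chi_n\to0$ in $L^1(\Omega)$, for each $m$ and at each point;

(iii) $\mathbb E[(Y\circ\tau_{s,z})\,\mathcal D\chi_n(s,z)]-\mathbb E[Y\,\mathcal D\chi_n(0)]\to0$, for each $(s,z)$ and each bounded local $Y$.

Then
$$\sum_mm\,\mathbb E\sigma_{m,n}(0)-D\,\mathbb E\nabla\chi_n(0)\to0.$$

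*Proof.* Let $\mathcal H$ be the vector space of locally integrable random solutions of
$$\partial_s\chi=\partial_t^2\chi-\sum_m\nabla_m^*(\mathsf a_m\nabla_m\chi)$$
such that $\partial_t\chi=Z_0\circ\tau_{s,z}$ and $\nabla\chi=Z_1\circ\tau_{s,z}$ for some $Z_0,Z_1\in L^{3/2}(\Omega)$, and $\sum_mm\,\mathbb E|\mathsf a_m\nabla_m\chi|<\infty$.

Suppose $\chi\in\mathcal H$ and $\mathbb EZ_1=0$. The function $t$ belongs to $\mathcal H$, so we may subtract $t\,\mathbb EZ_0$ from $\chi$. The shifts in $t$ and in $j$ are each ergodic. The mean ergodic theorem along the two coordinate directions gives
$$\mathbb E|\chi(s,z)-\chi(s,z')|=o(R)\quad\text{uniformly on }B_{2R}.$$
Lemma 3 then gives $\mathbb E\min(1,\mathsf a_1Z_1^2)=0$, so $Z_1=0$.

Consequently the linear functional $\sum_mm\,\mathbb E[\mathsf a_m\nabla_m\chi]$ on $\mathcal H$ vanishes whenever $\mathbb EZ_1$ does. It therefore equals $D\,\mathbb EZ_1$ for a constant $D$.

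Now take any subsequence of $\chi_n$, and a further subsequence along which $\partial_t\chi_n(0)$ and $\nabla\chi_n(0)$ converge weakly in $L^{3/2}$ to some $Z_0,Z_1$. By (iii), the weak limits at $(s,z)$ are $Z_i\circ\tau_{s,z}$.

Let $\varphi$ be a smooth bump of integral one, and subtract from $\chi_n$ the random constant $\iint\varphi(s)\varphi(t)\chi_n(s,t,0)\,ds\,dt$. Condition (i) controls the oscillation of $\chi_n$ in $z$. Together with (7), it also controls $\partial_s\int\varphi(t)\chi_n(s,t,0)\,dt$. So $\chi_n$ is bounded in $L^{3/2}(\Omega\times Q)$ for every bounded $Q$, and has a subsequential weak limit $\chi$.

Since $\mathsf a_m\in L^3$, condition (ii) gives $\sigma_{m,n}\rightharpoonup\mathsf a_m\nabla_m\chi$. The sums over $m$ have uniformly small tails by (i). Hence $\chi\in\mathcal H$, and the conclusion follows. ∎

**Proof of (A).** The function $-(NT)^{-1}\log\operatorname{Tr}e^{-TH_\delta}$ is convex in $\ell$ by Prékopa's theorem. Its derivative is $\Pi_n=\sum_mm\,\mathbb EV_m'(\nabla_mx)$. By Proposition 4 and (6), along admissible sequences,
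$$\Pi_n\to\Pi(\ell):=\sum_mm\,\mathbb EV'(\mathsf x_m).$$

Let $\ell_n\ne\ell_n'$ both tend to $\ell$. By a diagonal choice, take common parameters $N_n,\delta_n,T_n$, admissible for both sequences, such that $\Pi_n-\Pi=o(|\ell_n'-\ell_n|)$ at both points. Let $x,x'$ be the two stationary solutions, and put $\chi=(x'-x)/(\ell_n'-\ell_n)$.

Then $\chi-j$ is periodic and stationary, and (7) holds with $\sigma_m=a_m\nabla_m\chi$ and $h=-\delta(\chi-j)$. Testing against $\chi-j$ gives
$$\mathcal E:=\mathbb E\Big[(\partial_t\chi)^2+\sum_ma_m(\nabla_m\chi)^2+\delta(\chi-j)^2\Big]=\sum_mm\,\mathbb E\sigma_m=\frac{\Pi_n(\ell'_n)-\Pi_n(\ell_n)}{\ell_n'-\ell_n}.$$
By Cauchy–Schwarz, $\mathcal E\le\sum_mm^2\,\mathbb Ea_m\le C$.

For any random $X$, Hölder's inequality and (6) give
$$\|X\|_{3/2}^2\le C\,\mathbb E[a_1X^2],\qquad\|a_mX\|_{3/2}^2\le Cm^{-3-\alpha}\,\mathbb E[a_mX^2].\tag{8}$$
With Cauchy–Schwarz in $m$, this proves (i). Proposition 4 gives $a_m\to\mathsf a_m$ in $L^3$, which proves (ii). Translation covariance gives (iii). Since $\mathbb E\nabla\chi=1$, Proposition 5 yields
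$$\frac{\Pi(\ell_n')-\Pi(\ell_n)}{\ell_n'-\ell_n}\to D(\ell).$$
Both sequences were arbitrary, so $\Pi\in C^1$ and $\Pi'=D$. Moreover $1\le\mathcal E\,\mathbb E[1/a_1]$, so
$$D\ge1/\mathbb E[1/V''(\mathsf r)]>0.\tag{9}$$

By convexity, each increment of $E_N/N$ in $\ell$ lies asymptotically between the lower and upper Riemann sums of $\Pi$ for any fixed partition. The increments therefore converge to the integrals of $\Pi$. Confining particle $j$ to an interval of length $\ell/2$ centred at $j\ell$ gives
$$0\le E_N/N\le2\pi^2\ell^{-2}+\sum_mV(m\ell/2),$$
which tends to $0$ as $\ell\to\infty$. Hence $e$ exists, $e'=\Pi$ and $e''=D$. ∎

Thus $v=\ell\sqrt D$ and $K=\pi\rho^2/\sqrt D$. For $V=gr^{-\nu}$, (2) and (9) give $D\ge c_\nu g\ell^{-\nu-2}$, which is the bound on $K$ stated in §1.1.

## 5. Gaussian exponential moments

From now on $\ell$ is fixed and $N\to\infty$. Let $\varepsilon=\varepsilon_N\to0$, and let $B=B_N>0$ satisfy $B^2=O(\log(1/\varepsilon))$. Write $[k]=2|\sin(k/2)|$.

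**Proposition 6.** Let $b=b_N$ be real, smooth and compactly supported on $\mathbb R\times\mathbb Z_N$, with $\|b\|\le B$ and $\|\partial_tb\|+\|\nabla b\|\le\varepsilon B$. Then, for the ground-state process,
$$\log\mathbb E\,e^{\int b\nabla u}=\tfrac12Q(b)+o(B^2),$$
where
$$Q(b)=\sum_k\frac{[k]}{2\sqrt D}\iint e^{-\sqrt D[k]|t-t'|}\,\hat b_k(t)\overline{\hat b_k(t')}\,dt\,dt'.$$

*Proof.* Work first along an admissible sequence with $T\ge1/\varepsilon$, large enough to contain the support of $b$. The one-dimensional Sobolev inequality gives $\sup|b|^2\le3\varepsilon B^2\to0$.

Let $x,x'$ be the stationary solutions with sources $0$ and $b$, and put $w=x'-x$. Then $w$ solves (7) with $\sigma_m=a_m\nabla_mw$ and $h=\nabla^*b-\delta w$. Testing against $w$ gives
$$\mathcal E:=\int\mathbb E\Big[(\partial_tw)^2+\sum_ma_m(\nabla_mw)^2+\delta w^2\Big]dz=\int b\,\mathbb E\nabla w\,dz=\mathbb E_{\mu^b}F.$$

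*Step 1: an energy bound.* Put $\mathfrak e(z)=\mathbb E[a_1(\nabla w)^2]$. We claim that
$$\mathbb E|\nabla w|\le C(\sqrt{\mathfrak e}+\mathfrak e).\tag{10}$$
The gap $r'$ is log-concave; let $M=\mathbb E|r'|$. By (2) and Paley–Zygmund, $\mathbb P(|r'|\ge M/2)\ge2c_0$ for a universal $c_0>0$. Choose $C_0$ with $\mathbb P(|r|>C_0)\le c_0$.

If $M\le4C_0+4$, then $\mathbb E[1/a_1]\le C$ by (1) and (2), and Cauchy–Schwarz gives (10). Otherwise, with probability at least $c_0$, we have $|r|\le C_0$ and $|\nabla w|\ge M/4\ge1$. On that event $a_1|\nabla w|\ge c$. Hence $\mathfrak e\ge cM\ge c'\,\mathbb E|\nabla w|$, which again gives (10).

It follows that $\mathcal E\le CB\sqrt{\mathcal E}+C\sup|b|\,\mathcal E$, so $\mathcal E\le CB^2$. Applying this to $\lambda b$ and integrating over $0\le\lambda\le2$ gives
$$\mathbb E_\mu e^{2F}\le e^{CB^2}\le\varepsilon^{-C}.\tag{11}$$

*Step 2: $x'$ satisfies (M), uniformly in $z$.* Let $F_t$ be $F$ with the source translated by a time $|t|\le\varepsilon^{-1/2}$. Translation does not change the normalising constant. So the total variation distance between $\mu^b$ and its translate is at most $\mathbb E_{\mu^b}|F_t-F|$. By Hölder's inequality, interpolation between $L^1$ and $L^2$, (2), (3) and (11),
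$$\mathbb E_{\mu^b}|F_t-F|\le\Big\|\frac{d\mu^b}{d\mu}\Big\|_2^{2/p}\|F_t-F\|_p\le C_p\,\varepsilon^{-C/p}\varepsilon^{1/2}B\le C\varepsilon^{1/5}$$
for a large fixed $p$.

By (10), the average of $\mathbb E|\nabla_mw|/m$ over any time interval of length $\varepsilon^{-1/2}$ is also at most $C\varepsilon^{1/5}$. Put $X=\nabla_mx(z)/m$ and $X'=\nabla_mx'(z)/m$. These two estimates give the first of the following bounds, and (11) gives the second. For $\delta\le\eta\le1$,
$$\mathbb P(X'<\eta)\le\mathbb P(X<2\eta)+C\varepsilon^{1/5}/\eta,\qquad\mathbb P(X'<\eta)\le\varepsilon^{-C}\,\mathbb P(X<\eta)^{1/2}.$$
Use the first when $\eta^{p+1}\ge\varepsilon^{1/5}$ and the second otherwise. Since $x$ satisfies (M) for every exponent, $\mathbb P(X'<\eta)\le C_p\eta^p$. The same argument bounds $\mathbb P(|r'|>1/\eta)$ for all $\eta\le1$. Therefore (6) and (8) hold for the pair $x,x'$.

*Step 3: the mean flux.* On the torus, solve
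$$(-\partial_t^2+D\nabla^*\nabla+\delta)\varphi=\nabla^*b,$$
and put $\zeta=\nabla\varphi$. The map $b\mapsto\zeta$ is a Fourier multiplier bounded by $1/D$, so $\zeta$ obeys the same bounds as $b$ up to a constant. We claim that
$$\sum_mm\int\zeta\,\mathbb E\sigma_m=D\int\zeta\,\mathbb E\nabla w+o(B^2).\tag{12}$$

Let a superscript $y$ denote the fields obtained with source $b(\cdot+y)$. Apply Proposition 5 to
$$(\chi_N,\sigma_{m,N},h_N)=B^{-2}\int\zeta(y)\,(w^y,\sigma^y_m,h^y)\,dy.$$
The fields with superscript $y$ at $z$ have the law of the original fields at $z+y$. Condition (i) thus follows from Minkowski's inequality, Cauchy–Schwarz, (8) and $\mathcal E\le CB^2$. In particular, $\|h_N\|_2\le C(\varepsilon+\sqrt\delta)$.

By covariance, for large $N$ the difference in (iii) is at most $C_YB^{-1}\|\zeta(\cdot-z)-\zeta\|$, which tends to $0$.

For (ii), at a fixed point,
$$\mathbb E|\sigma_{m,N}-\mathsf a_m\nabla_m\chi_N|\le C_m\Big(B^{-2}\int\zeta(y)^2\,\|a^y_m-\mathsf a_m\|_3^2\,dy\Big)^{1/2}.$$
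The measures $B^{-2}\zeta^2dy\otimes\mathbb P$ have bounded mass, and
$$B^{-2}\int\zeta(y)^2\,\|\nabla_mw^y\|_{3/2}^2\,dy\le C_m\sup|\zeta|^2\to0.$$
With Proposition 4, this shows that $a_m^y-\mathsf a_m\to0$ in these measures. The $L^4$ bounds in (6) then give (ii). The conclusion of Proposition 5 is exactly (12).

*Step 4: conclusion.* Test the equation for $\mathbb Ew$ against $\varphi$, and the equation for $\varphi$ against $\mathbb Ew$. Subtracting gives
$$\mathbb E_{\mu^b}F-\int b\zeta=D\int\zeta\,\mathbb E\nabla w-\sum_m\int\nabla_m\varphi\;\mathbb E\sigma_m.$$
We have $\|\nabla_m\varphi-m\zeta\|\le CmB\min(1,m\varepsilon)$, and (8) gives $\sum_mm^{3+\alpha}\|\mathbb E\sigma_m\|^2\le CB^2$. So $\nabla_m\varphi$ can be replaced by $m\zeta$ at a total cost $o(B^2)$. By (12),
$$\mathbb E_{\mu^b}F=\int b\zeta+o(B^2).$$

Apply this to $\lambda b$ and integrate over $0\le\lambda\le1$, using Step 1 for domination. This gives $\log\mathbb E_\mu e^F=\frac12\int b\zeta+o(B^2)$.

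When the cutoffs are removed at fixed $N$, $\mathbb E_\mu e^F$ converges to its ground-state value, by (11). Also $\int b\zeta\to Q(b)$, because
$$\int\frac{[k]^2e^{i\omega t}}{\omega^2+D[k]^2}\,\frac{d\omega}{2\pi}=\frac{[k]}{2\sqrt D}\,e^{-\sqrt D[k]|t|}.$$
Choose the admissible sequence so that the resulting errors are $o(B^2)$. ∎

**Corollary 7.** Fix $d$. Let $f^1,\dots,f^d$ be real functions on $\mathbb Z_N$ with Fourier support in $|k|\le\varepsilon$ and $\sum_{a,k}|k||\hat f^a_k|^2\le B^2$. For arbitrary times $t_a=t_a(N)$, put
$$G=\sum_{a,j}f^a_j\,\nabla u_j(t_a),\qquad\Sigma=\sum_{a,a',k}\frac{|k|}{2\sqrt D}\,e^{-\sqrt D|k||t_a-t_{a'}|}\,\hat f_k^a\overline{\hat f_k^{a'}}.$$
Then $\log\mathbb Ee^G=\Sigma/2+o(B^2)$.

If $B$ is bounded and $\Sigma\to\Sigma_\infty$, then $G\to\mathcal N(0,\Sigma_\infty)$ in law and in all moments. For this conclusion, the support condition can be replaced by $\sum_{|k|>\kappa}|k||\hat f^a_k|^2\to0$ for every $\kappa>0$.

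*Proof.* The zero mode does not contribute. Let $\vartheta$ be a smooth probability density supported in $[-1,1]$, fix a large $\Lambda$, and set
$$\hat b_k(t)=\sum_a\hat f^a_k\,\Lambda|k|\,\vartheta\bigl(\Lambda|k|(t-t_a)\bigr).$$
Proposition 6 applies to every fixed multiple of $b$, after multiplying $B$ and $\varepsilon$ by constants. Since $|t-t_a|\le1/(\Lambda|k|)$ in each term,
$$Q(b)=\Sigma+O(B^2/\Lambda)+o(B^2).$$

Integration by parts gives $G-F=\int g\,\partial_tu$ with $\|g\|^2\le CB^2/\Lambda$. By (3) and Hölder's inequality, for $0<\theta<1$,
$$(1+\theta)\log\mathbb Ee^{F/(1+\theta)}-\frac{CB^2}{\theta\Lambda}\le\log\mathbb Ee^G\le\frac{\log\mathbb Ee^{(1+\theta)F}}{1+\theta}+\frac{CB^2}{\theta\Lambda}.$$
Let $N\to\infty$, then $\Lambda\to\infty$, then $\theta\to0$. This proves the first assertion. Applying it to multiples of $G$ gives the Gaussian limit.

Under the weaker condition, discard the modes $|k|>\varepsilon$, with $\varepsilon\to0$ slowly. The error tends to zero in every $L^p$, by Lemma 1(a) and (2). ∎

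## 6. Proofs of (B)–(E)

### 6.1 From labels to positions

Let $X_j(t)=x_j(t)-x_0(0)$ be the process seen from a particle. The unlabelled process is $X$ translated by an independent uniform point of the circle. Split the circle into gaps and use cyclic invariance. For any functional $\Gamma$ of the unlabelled process and any $n\ge1$, this gives
$$\mathbb E\,\Gamma=\frac1{n\ell}\,\mathbb E\int_0^{X_n(0)}\Gamma(X-y)\,dy.$$
We draw two consequences.

**(P1)** If $\Gamma_N(X-y)$ converges in law to the same limit for every fixed $y\ge0$, then so does $\Gamma_N$. Indeed, for bounded test functions, replacing $X_n(0)$ by $n\ell$ costs $O(\sqrt{\log n}/n)$ by Lemma 1(b). Let $N\to\infty$ and then $n\to\infty$.

**(P2)** If $\|\Gamma_N(X-y)\|_p\le C_p(1+y)$ for all $p$ and $y\ge0$, then all moments of $\Gamma_N$ are bounded. Take $n=1$, and use Cauchy–Schwarz and Lemma 1(a).

**Lemma 8.** For a Schwartz function $\phi$, $\lambda\ge1$ and $|t|\le N$,
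$$\sum_{j\in\mathbb Z}\phi\Big(\frac{X_j(t)-y}\lambda\Big)=\rho\lambda\int\phi-\rho\sum_{j\in\mathbb Z}\phi\Big(\frac{j\ell-y}\lambda\Big)\nabla u_j(t)+\mathcal R,$$
where $\|\mathcal R\|_p\le C_{p,\phi}\,\lambda^{-1}\log^2(2+\lambda+|y|+|t|)$.

*Proof.* Put $\tilde u_j=u_j(t)-u_0(0)$ and $\phi_j=\phi((j\ell-y)/\lambda)$. By Taylor's formula, the $j$th term on the left equals $\phi_j+\rho(\phi_j-\phi_{j-1})\tilde u_j$, up to an error at most
$$C\lambda^{-2}(1+|j\ell-y|/\lambda)^{-2}(1+|\tilde u_j|)^4.$$
Sum the errors using Lemma 1(b), and sum the linear terms by parts. Poisson summation gives $\sum_j\phi_j=\rho\lambda\int\phi+O(1/\lambda)$. ∎

### 6.2 Proof of (B)

For the configuration $X-y$, Lemma 8 reduces a linear combination of the statistics to the variable $G$ of Corollary 7. The times are $Rt_a$, and $f^a$ is the periodisation of $-\rho\,\phi_a((j\ell-y)/R)$.

We have $\sum_k|\hat f^a_k|^2\le CR$ and $\sum_kk^2|\hat f_k^a|^2\le C/R$, so the second part of the corollary applies. Substitute $k=\ell\xi/R$. By Poisson summation, $\Sigma$ is, up to $o(1)$, a Riemann sum with mesh $2\pi R/L\to0$ for
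$$\frac{\rho^2}{4\pi\sqrt D}\sum_{a,a'}\int|\xi|\,e^{-v|\xi||t_a-t_{a'}|}\,\hat\phi_a\overline{\hat\phi_{a'}}\,d\xi.$$
The prefactor is $K/4\pi^2$. Now (P1) gives convergence in law. Lemmas 1 and 8 verify the hypothesis of (P2), which gives convergence of moments. ∎

### 6.3 Proof of (C)

If $n\to\infty$ and $n/N\to0$, then
$$\frac1N\sum_{k\ne0}|k|\,\frac{\sin^2(kn/2)}{\sin^2(k/2)}\sim\frac2\pi\log n,$$
and the modes $|k|>\kappa$ contribute $O_\kappa(1)$. Corollary 7 with $f=\mathbf 1_{[0,n)}/\sqrt{\log n}$ gives
$$\frac{X_n(0)-n\ell}{\sqrt{\log n}}\Rightarrow\mathcal N\Big(0,\frac1{\pi\sqrt D}\Big).$$

Let $M(y)=\#\{j\ge1:X_j(0)\le y\}$. Then $M(y)\ge n$ exactly when $X_n(0)\le y$. Hence, for fixed $y$,
$$\frac{M(y+R)-M(y)-\rho R}{\sqrt{\log R}}$$
is asymptotically normal with variance $\rho^2/(\pi\sqrt D)=K/\pi^2$. The same equivalence and Lemma 1(b) give $\|M(y)-\rho y\|_p^2\le C_p\log(2+y)$. Apply (P1) and (P2). ∎

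### 6.4 Proof of (D)

Put $\xi=\xi_N$ and $k=\ell\xi$. The function
$$\Phi=e^{i\xi\bar u}\Big(\sum_{j\in\mathbb Z_N}e^{ikj}\,\nabla u_j\Big)\psi$$
is invariant under relabelling and has total momentum $\xi$.

Apply Corollary 7 to $f_j=(N|k|)^{-1/2}\cos kj$ at times $0$ and $t/|\xi|$. Convergence of second moments and orthogonality of distinct modes give, for every $t>0$,
$$\frac{\langle\Phi,e^{-t(H-E_N)/|\xi|}\Phi\rangle}{\langle\Phi,\Phi\rangle}=e^{-t|\xi|/(2N)}\bigl(e^{-vt}+o(1)\bigr).$$
So the normalised spectral measure of $(H-E_N)/|\xi|$ in the state $\Phi$ converges to the point mass at $v$. The spectrum is discrete, and (D) follows. ∎

### 6.5 Proof of (E)

For $y\in\{0,R\}$, let $P_y(Y)=L\Psi(y,Y)^2$ be the density of the other particles given a particle at $y$. Then
$$\gamma_N(R)=\rho\int\sqrt{P_0P_R}\,dY.$$
Under $P_y$, the configuration $\{y\}\cup Y$ has the law of $y+X(0)$.

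Choose an even Schwartz function $\vartheta$ with $\vartheta(0)=1$, such that $\hat\vartheta\ge0$ is supported in $1\le|\xi|\le2$. Fix $0<\beta<1/2$ and put
$$\phi_0(x)=\int_{R^\beta}^{R^{1-\beta}}\vartheta(x/\lambda)\,\frac{d\lambda}\lambda,\qquad\phi(x)=\sum_{n\in\mathbb Z}\bigl[\phi_0(x+nL)-\phi_0(x-R+nL)\bigr].$$
Since $\int_0^\infty\hat\vartheta=\pi$, we have $0\le\hat\phi_0(\xi)\le\pi/|\xi|$. Poisson summation and the decay of $\vartheta$ give
$$J:=\phi(0)-\phi(R)=\frac1L\sum_{\xi\in\frac{2\pi}L\mathbb Z}\hat\phi_0(\xi)\,|1-e^{i\xi R}|^2=2(1-2\beta)\log R+o(1).$$

Let $\Gamma(Y)=\sum_{x\in Y}\phi(x)$. Integrate Lemma 8 over $d\lambda/\lambda$, and use $\int\vartheta=0$. Under $P_y$ this gives
$$\Gamma=-\phi(y)+G_y+\mathcal R_y,\qquad G_y=-\rho\sum_{j\in\mathbb Z_N}\phi(y+j\ell)\,\nabla u_j,$$
with $\|\mathcal R_y\|_p\le C_pR^{-\beta}\log^2R$.

The coefficients of $G_y$ have Fourier support in $|k|\le2\ell R^{-\beta}$. For both values of $y$, the quantity $\Sigma$ of Corollary 7 is
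$$\Sigma=\frac K{2\pi L}\sum_\xi|\xi|\,\hat\phi_0(\xi)^2\,|1-e^{i\xi R}|^2\le\frac{KJ}2.$$
The corollary, with $B^2=O(\log R)$, therefore gives
$$\log\mathbb E_{P_y}e^{\pm G_y/K}\le\frac J{4K}+o(\log R).$$

Let $\mathcal G=\{Y:|\mathcal R_0|\le1,\ |\mathcal R_R|\le1\}$. By Cauchy–Schwarz,
$$\int_{\mathcal G}\sqrt{P_0P_R}\le\Big(\int_{\mathcal G}e^{\Gamma/K}P_0\Big)^{1/2}\Big(\int_{\mathcal G}e^{-\Gamma/K}P_R\Big)^{1/2}\le\exp\Big(-\frac J{2K}+\frac J{4K}+o(\log R)\Big).$$
The complement of $\mathcal G$ contributes at most $\sum_yP_y(|\mathcal R_y|>1)^{1/2}$, which is smaller than every negative power of $R$. Hence
$$\gamma_N(R)\le R^{-(1-2\beta)/(2K)+o(1)}.$$
Letting $\beta\to0$ completes the proof. ∎

## References

1. F. D. M. Haldane, J. Phys. C 14 (1981), 2585; Phys. Rev. Lett. 47 (1981), 1840.
2. D. C. Mattis, E. H. Lieb, J. Math. Phys. 6 (1965), 304.
3. A. Lenard, J. Math. Phys. 5 (1964), 930.
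4. B. Sutherland, J. Math. Phys. 12 (1971), 246; Phys. Rev. A 4 (1971), 2019.
5. G. Benfatto, G. Gallavotti, A. Procacci, B. Scoppola, Comm. Math. Phys. 160 (1994), 93.
6. G. Benfatto, V. Mastropietro, *Universality relations in non-solvable quantum spin chains*, arXiv:0907.2837.
7. G. Benfatto, P. Falco, V. Mastropietro, *Universal relations for non solvable statistical models*, arXiv:0909.2707; *Universality of one-dimensional Fermi systems I, II*, arXiv:1303.3681, 1303.3684.
8. M. Dalmonte, G. Pupillo, P. Zoller, *1D quantum liquids with power-law interactions: the Luttinger staircase*, arXiv:1004.5035.
9. S. De Palo, E. Orignac, R. Citro, M. L. Chiofalo, *The low-energy excitation spectrum of one-dimensional dipolar quantum gases*, arXiv:0801.1200.
10. L. C. F. Ferreira, J. C. Valencia-Guevara, *Periodic solutions for a 1D-model with nonlocal velocity via mass transport*, arXiv preprint, 2014.
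11. H. J. Brascamp, E. H. Lieb, *Some inequalities for Gaussian measures and the long-range order of the one-dimensional plasma*, in Functional Integration and its Applications, Oxford, 1975.
12. J. Boursier, *Optimal local laws and CLT for the circular Riesz gas*, arXiv:2112.05881.
13. Y. R. Pei, *Uniform displacement bounds and Gibbs limits for periodic one-dimensional Riesz gases*, arXiv:2609.28503.
14. T. Funaki, H. Spohn, Comm. Math. Phys. 185 (1997), 1.
15. A. Naddaf, T. Spencer, Comm. Math. Phys. 183 (1997), 55.
16. S. Armstrong, W. Wu, *$C^2$ regularity of the surface tension for the $\nabla\phi$ interface model*, arXiv:1909.13325.
17. S. Armstrong, P. Dario, *Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models*, arXiv:2203.14926.
18. O. A. McBryan, T. Spencer, Comm. Math. Phys. 53 (1977), 299.
19. C. Borell, Ark. Mat. 12 (1974), 239.
20. H. J. Brascamp, E. H. Lieb, J. Funct. Anal. 22 (1976), 366.
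21. G. Da Prato, J. Zabczyk, *Ergodicity for Infinite Dimensional Systems*, Cambridge University Press, 1996, Chapters 6 and 8.
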